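\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\title{Quadratic Gr\"obner bases of lattice polytopes with long edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the toric ideal of a lattice polytope has a quadratic Gr\"obner basis as soon as all edges are longer than a constant which depends only on the dimension. For dilations of a $d$-dimensional polytope, every factor $c\geq d$ suffices. The proof rests on a subdivision theorem which also gives unimodular covers of polytopes with long edges.
\end{abstract}

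\section{Introduction}

Let $K$ be a field and $P\subset\RR^d$ a {\em lattice $d$-polytope}, that is, a $d$-dimensional convex polytope with vertices in $\ZZ^d$. Write $K[X]=K[\{x_a\,|\,a\in P\cap\ZZ^d\}]$ and define
$$
\pi:K[X]\longrightarrow K[s,t_1^{\pm1},\ldots,t_d^{\pm1}],\qquad \pi(x_a)=s\,t_1^{a_1}\cdots t_d^{a_d}.
$$
The image of $\pi$ is the {\em toric ring} $K[P]$, and its kernel is the {\em toric ideal} $I_P$. The {\em length} of an edge of $P$ is one less than the number of lattice points on it. Our general reference is \cite{Stu}.

Each of the following properties implies the next:
\begin{enumerate}
\item[(i)] $I_P$ has a quadratic Gr\"obner basis;
\item[(ii)] $K[P]$ is a Koszul algebra;
\item[(iii)] $I_P$ is generated in degree two.
\end{enumerate}
Property (i) is usually established one family at a time, by exploiting a special combinatorial structure. The nested configurations of Aoki, Hibi, Ohsugi and Takemura \cite{AHOT} are an example. The property can fail even for the base polytope of a matroid \cite{BCLLM,DFMR}. Sturmfels \cite[Conjecture 2.9 and the discussion after it]{Stu2} suggested that it might hold for all smooth normal polytopes.

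One expects the three properties to hold whenever $P$ is large enough, whatever its shape. For dilations, Bruns, Gubeladze and Trung \cite{BGT} proved that $K[cP]$ is Koszul if $c\geq d$. Eisenbud, Reeves and Totaro \cite{ERT} found quadratic Gr\"obner bases for high Veronese subrings after a generic change of coordinates, and Shibuta \cite{Shi} did so in the given coordinates. Their thresholds are expressed in terms of the defining ideal of the ring. For a polytope which is not a dilation, the natural measure of size is the length of the shortest edge. Gubeladze \cite{Gub} proved that, if all edges have length at least $4d(d+1)$, then every lattice point of $nP$ is a sum of $n$ lattice points of $P$. Haase and Hofmann \cite{HH} halved this bound.

Our main result says that long edges imply the strongest of the three properties. No assumption is made on the singularities or on the number of faces.

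\bigskip

\noindent
{\bf Theorem \ref{main1}.}
{\it If every edge of a lattice $d$-polytope $P$ has length at least $\ell(d)=(2d)^{11d+8}$, then $I_P$ has a quadratic Gr\"obner basis.}

\bigskip

In particular, the suggestion of Sturmfels is correct for all smooth polytopes with edges of length at least $\ell(d)$. For dilations we obtain (i) in the whole range in which \cite{BGT} gives (ii).

\bigskip

\noindent
{\bf Theorem \ref{main2}.}
{\it For every lattice $d$-polytope $P$ and every integer $c\geq d$, the ideal $I_{cP}$ has a quadratic Gr\"obner basis.}

\bigskip

The geometric part of the proof occupies Section 3. There we show that a polytope with long edges has a regular subdivision in which every cell is a large dilation of a lattice polytope, with a factor that varies from cell to cell. In Section 4 we construct a single monomial order adapted to all these factors. Section 5 contains applications to toric varieties, unimodular covers and unimodular triangulations.

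The number $\ell(d)$ is probably far from optimal; Example \ref{lower} gives a linear lower bound. Our initial ideals are in general not squarefree, and the question for smooth polytopes with short edges is not settled here.

\section{Motivation from selection models}

In the statistical models of \cite{AHOT}, each person selects a collection of items subject to some rules, and the probability of a selection is proportional to the product of parameters attached to its items. Suppose that the admissible selections are the lattice points of a polytope $P$. By \cite{DS}, binomial generators of $I_P$ provide the moves of a Markov chain for testing the model. A quadratic binomial changes the selections of only two persons at a time. The method of sorting gives such moves when the rules bound the numbers of items taken from intervals of a list. It does not apply to general linear rules.

\begin{Example}
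\label{budget}
A shop sells $d+1\geq3$ kinds of items at pairwise coprime prices $n_0,\ldots,n_d$, and each customer spends exactly $N=n_0\cdots n_d$. The possible purchases are the lattice points of the simplex
$$
P=\Big\{a\in\RR_{\geq0}^{d+1}\ \Big|\ \sum_{i=0}^d n_ia_i=N\Big\}.
$$
We identify the lattice points of its affine hull with $\ZZ^d$. The edge joining the $i$th and the $j$th vertex has length $N/(n_in_j)$. These lengths have greatest common divisor $1$, so $P$ is not a proper dilation of a lattice polytope, and theorems on Veronese subrings give no information. Theorem \ref{main1} applies as soon as all prices are at least $\ell(d)$.
\end{Example}

\section{Divisible subdivisions}

For $a,b\in\ZZ^d$, we write $a\equiv b\pmod M$ if $a-b\in M\ZZ^d$. A lattice polytope is called {\em $M$-divisible} if all its vertices are congruent modulo $M$. Equivalently, it is a lattice translate of $MQ$ for a lattice polytope $Q$. A subdivision of a polytope is {\em regular} if its maximal cells are the domains of linearity of a convex piecewise linear function.

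For a polytope $Q\subset\RR^d$ and $\xi\in\RR^d$, set
$$
\varphi_Q(\xi)=\min_{x\in Q}\langle\xi,x\rangle,\qquad
Q^\xi=\{x\in Q\,|\,\langle\xi,x\rangle=\varphi_Q(\xi)\}.
$$
The normal cone of a vertex $v$ of $Q$ is $N_v=\{\xi\,|\,v\in Q^\xi\}$.

Fix a lattice $d$-polytope $P$. We call a polytope $E\subset P$ {\em full} if it has the same dimension as the smallest face of $P$ containing it. We shall shrink $P$ in $d$ steps. The $j$th step makes the full faces of dimension $j$ divisible, and keeps the congruences obtained earlier. It does so by moving the vertices by vectors of the form $th$, where $t$ is congruent to $1$ for the new modulus and to $0$ for the old ones. (Coprime dilation factors are also combined, in a different way, by Liu \cite{Liu}.)

\begin{Lemma}
\label{shrink}
Let $1\leq j\leq d$, and let $M,t$ be positive integers with $t\equiv1\pmod M$. Let $Q\subset P$ be a lattice $d$-polytope whose edges have length at least $4dMt$. Then there is a lattice $d$-polytope $Q'\subset Q$ whose edges have length at least $t$ and which has the following properties for all $\xi\in\RR^d$:
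\begin{enumerate}
\item[{\em (a)}] every vertex of $Q'^{\,\xi}$ is congruent modulo $t$ to a vertex of $Q^\xi$;
\item[{\em (b)}] if $Q^\xi$ is full of dimension at least $j$, then $Q'^{\,\xi}\subset Q^\xi$ and $\dim Q'^{\,\xi}=\dim Q^\xi$;
\item[{\em (c)}] if $Q^\xi$ is full of dimension $j$, then $Q'^{\,\xi}$ is $M$-divisible.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a lattice point $a_G$ in each $j$-dimensional face $G$ of $P$.

\medskip
\noindent
{\em Step 1. The admissible vectors at a vertex.}
Let $v$ be a vertex of $Q$ and $C_v=\RR_{\geq0}(Q-v)$. For $h\in C_v$, let $G_v(h)$ be the smallest face of $P$ containing $v+\varepsilon h$ for small $\varepsilon>0$. If $h=\sum_i\alpha_i(q_i-v)$ with $\alpha_i>0$ and $q_i\in Q$, then $G_v(h)$ is the smallest face of $P$ containing $v$ and all the $q_i$. Let $H_v$ be the set of those $h\in C_v\cap\ZZ^d$ for which either
\begin{itemize}
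\item $\dim G_v(h)>j$, or
\item $\dim G_v(h)=j$ and $v+h\equiv a_{G_v(h)}\pmod M$.
\end{itemize}

Let $E$ be a full face of $Q$ of dimension at least $j$ with $v\in E$, and let $G$ be the smallest face of $P$ containing $E$. The cone $\RR_{\geq0}(E-v)$ spans the linear space parallel to $G$. Hence its relative interior contains a lattice vector $h$ in any prescribed residue class modulo $M$ of lattice vectors parallel to $G$. For such a vector we have $G_v(h)=G$. Thus
\begin{equation}
\label{meets}
H_v\cap\RR_{\geq0}(E-v)\neq\emptyset .
\end{equation}
Taking $E=Q$, we see that $H_v$ is nonempty.

Call $h\in H_v$ {\em short} if $h=\sum_i\alpha_iu_i$, where the $u_i$ are at most $d$ primitive edge vectors of $Q$ at $v$ and $0<\alpha_i\leq M$. There are finitely many short vectors. By the assumption on the edges,
\begin{equation}
\label{room}
v+4th\in Q\qquad\mbox{for every short }h\in H_v .
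\end{equation}
By Carath\'eodory's theorem, any $h\in H_v$ is a positive combination of at most $d$ primitive edge vectors. Reducing the coefficients modulo $M$ into the interval $(0,M]$ changes neither $G_v(h)$ nor the class of $h$ modulo $M$. Thus $h$ is the sum of a short vector and an element of $C_v$. It follows that
$$
g_v(\xi)=\min_{h\in H_v}\langle\xi,h\rangle\qquad(\xi\in N_v)
$$
is attained at a short vector. The function $g_v$ is nonnegative, concave and piecewise linear on $N_v$.

\medskip
\noindent
{\em Step 2. Passing along an edge.}
Let $[v,w]$ be an edge of $Q$, and write $w=v+Lu$ with $u$ primitive and $L>0$. Let $r$ be the integer with
$$
\frac{L}{4t}<r\leq\frac{L}{4t}+M,\qquad r\equiv L\pmod M .
$$
We claim that
\begin{equation}
\label{transfer}
h-ru\in H_w\qquad\mbox{for every short }h\in H_v .
\end{equation}
Indeed,
$$
h-ru=\frac1{4t}\big((v+4th)-w\big)+\Big(\frac rL-\frac1{4t}\Big)(v-w),
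$$
and both coefficients are positive. By (\ref{room}), this vector lies in $C_w$, and the face $G_w(h-ru)$ contains $v$ and $v+4th$. Hence it contains $G_v(h)$. Moreover $w+h-ru\equiv v+h\pmod M$. This proves (\ref{transfer}).

If $\xi\in N_v\cap N_w$, then $\langle\xi,u\rangle=0$, so (\ref{transfer}) gives $g_w(\xi)\leq g_v(\xi)$. By symmetry we have equality. Since the graph of each face $Q^\xi$ is connected, the functions $g_v$ glue to a continuous function $g$ on $\RR^d$.

\medskip
\noindent
{\em Step 3. Construction of $Q'$.}
We show that $f=\varphi_Q+tg$ is concave. It is concave on each $N_v$. Let $[v,w]$ be an edge as in Step 2, and let $\xi$ be a generic point of the wall $N_v\cap N_w$. Near $\xi$, the function $g$ is given by a short vector $h\in H_v$ on the side of $N_v$, and by a short vector $h'\in H_w$ on the side of $N_w$. By continuity, $h'=h+su$ for some integer $s$. For $\xi'$ near $\xi$ in the interior of $N_w$, we have $\langle\xi',u\rangle<0$, and (\ref{transfer}) gives
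$$
\langle\xi',h+su\rangle\leq\langle\xi',h-ru\rangle .
$$
Hence $s\geq-r$. The gradients of $f$ on the two sides differ by
\begin{equation}
\label{bend}
(w+th')-(v+th)=(L+ts)u,\qquad L+ts\geq\frac{3L}{4}-tM\geq t .
\end{equation}
Thus, near $\xi$, the function $f$ is the minimum of two distinct linear forms. It follows that $f$ is concave on generic lines, and hence everywhere by continuity.

Since $f$ is also positively homogeneous, $f=\varphi_{Q'}$ for a polytope $Q'$. By (\ref{bend}), the normal fan of $Q'$ refines that of $Q$. In particular $\dim Q'=d$. Every vertex of $Q'$ has the form $v+th$, where $h\in H_v$ is short, and its normal cone lies in $N_v$. Hence $Q'$ is a lattice polytope, $Q'\subset Q$ by (\ref{room}), and (a) holds.

Consider an edge of $Q'$. If its normal cone meets the interior of some $N_v$, then both of its ends are congruent to $v$ modulo $t$. Otherwise its normal cone lies in a wall, and (\ref{bend}) applies. In both cases its length is at least $t$.

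\medskip
\noindent
{\em Step 4. The full faces.}
Suppose that $Q^\xi$ is full of dimension at least $j$. By (\ref{meets}) we have $g(\xi)=0$, and so $Q'^{\,\xi}\subset Q^\xi$. The refinement of normal fans gives $\dim Q'^{\,\xi}\geq\dim Q^\xi$. This proves (b).

If this dimension is $j$, let $G$ be the $j$-dimensional face of $P$ containing $Q^\xi$. Let $v+th$ be a vertex of $Q'^{\,\xi}$, written as in Step 3. Both $v$ and $v+th$ lie in $G$, so $G_v(h)\subset G$. As $h\in H_v$, we must have $G_v(h)=G$ and
$$
v+th\equiv v+h\equiv a_G\pmod M .
$$
This proves (c).
\end{proof}

\begin{Example}
Let $P=Q=[0,49]$, $j=1$, $a_P=0$, $M=3$ and $t=4$. The short vectors at $0$ and $49$ are $3$ and $-1$, respectively. Hence $Q'=[12,45]$. This segment is $3$-divisible, and the remaining segments $[0,12]$ and $[45,49]$ are $4$-divisible.
\end{Example}

\begin{Theorem}
\label{subdivision}
Let $M_0,\ldots,M_d$ be pairwise coprime positive integers with product $\Pi$. Suppose that every edge of a lattice $d$-polytope $P$ has length at least $(8d)^d\,\Pi^2$. Then $P$ has a regular subdivision into lattice polytopes, each of which is $M_i$-divisible for some $i$.
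\end{Theorem}

\begin{proof}
Set $\ell_j=(8d)^{d-j}\,\Pi\,M_{j+1}\cdots M_d$ for $0\leq j\leq d$. For $j\geq1$, the Chinese remainder theorem gives an integer $t_j$ with
$$
\ell_j\leq t_j\leq2\ell_j,\qquad t_j\equiv0\pmod{M_0\cdots M_{j-1}},\qquad t_j\equiv1\pmod{M_j}.
$$
Note that $4dM_jt_j\leq\ell_{j-1}$. We can therefore apply Lemma \ref{shrink} successively, with the data $(j,M_j,t_j)$, to obtain
$$
P=P_0\supset P_1\supset\cdots\supset P_d ,
$$
where the edges of $P_j$ have length at least $\ell_j$.

Fix $\xi\in\RR^d$. We use the following two facts.
\begin{enumerate}
\item[(A)] If $P_j^\xi$ is $M_i$-divisible with $i\leq j$, then all vertices of $P_j^\xi,P_{j+1}^\xi,\ldots,P_d^\xi$ are congruent modulo $M_i$.
\item[(B)] For each $j$, the face $P_j^\xi$ is $M_i$-divisible for some $i\leq j$, or is full of dimension greater than $j$.
\end{enumerate}
Fact (A) follows from Lemma \ref{shrink}(a). Fact (B) holds for $j=0$, since a point is $M_0$-divisible. The inductive step follows from (A) in the first alternative, and from Lemma \ref{shrink}(b) and (c) in the second.

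Now consider the regular subdivision of $P$ given by the lower faces of
$$
\conv\Big(\bigcup_{j=0}^d P_j\times\{-j\}\Big)\subset\RR^{d+1}.
$$
Its cells are the polytopes $\conv\big(\bigcup_{j\in J}P_j^\xi\big)$, where $\xi\in\RR^d$ and $J$ is the set of indices minimizing $\varphi_{P_j}(\xi)-j$. Let $j=\min J$. If $P_j^\xi$ were full of dimension greater than $j$, then we would have $j<d$ and $\varphi_{P_{j+1}}(\xi)=\varphi_{P_j}(\xi)$ by Lemma \ref{shrink}(b). This contradicts $j\in J$. By (B) and (A), the cell is therefore $M_i$-divisible for some $i\leq j$.
\end{proof}

A triangulation is {\em flag} if every set of pairwise adjacent vertices is a face. We shall need the following refinement of Theorem \ref{subdivision}.

\begin{Corollary}
\label{flag}
Suppose that every edge of a lattice $d$-polytope $P$ has length at least $(2d)^{11d+8}$. Then there exist a regular flag lattice triangulation $\Delta$ of $P$, a total order on its vertices, and integers $k_v\geq d+1$ attached to its vertices, such that
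\begin{equation}
\label{chain}
k_v\mid k_w\quad\mbox{and}\quad v\equiv w\pmod{k_v}
\end{equation}
for every edge $\{v,w\}$ of $\Delta$ with $v<w$.
\end{Corollary}

\begin{proof}
Let $m_0,\ldots,m_d$ be the first $d+1$ primes greater than $d$. They are among the first $2d$ primes, so $m_i\leq(2d)^2$. With $M_i=m_i^2$ we have
$$
(8d)^d\,\Pi^2\leq(2d)^{3d}(2d)^{8(d+1)},
$$
so Theorem \ref{subdivision} applies.

For each nonempty face $\tau$ of the resulting subdivision, let $k_\tau$ be the product of those $m_i$ for which $\tau$ is $m_i^2$-divisible. Then $k_\tau\geq d+1$, and $\tau=p+k_\tau^2\tau_0$ for a vertex $p$ of $\tau$ and a lattice polytope $\tau_0$. Choose $k_\tau$ vertices of $\tau_0$, with repetitions allowed, which span its affine hull. Their sum $q$ is a lattice point in the relative interior of $k_\tau\tau_0$. Set $b_\tau=p+k_\tau q$. This point lies in the relative interior of $\tau$, and is congruent to all vertices of $\tau$ modulo $k_\tau$. If $\tau'\subset\tau$, then $k_\tau\mid k_{\tau'}$ and $b_{\tau'}\equiv b_\tau\pmod{k_\tau}$.

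Let $\Delta$ be the barycentric subdivision with the vertices $b_\tau$. Its faces correspond to chains, so it is flag. It arises by successive stellar subdivisions, so it is regular (see \cite{DRS}). Attach $k_\tau$ to $b_\tau$, and order the vertices by decreasing $\dim\tau$, with ties broken arbitrarily. Then (\ref{chain}) holds.
\end{proof}

\section{Quadratic Gr\"obner bases}

Let $\Delta$ be a regular lattice triangulation of $P$ with vertex set $V$. We identify its faces with subsets of $V$. Each $a\in P$ has a vector $\lambda(a)\in\RR_{\geq0}^V$ of barycentric coordinates, whose support is a face. For $z\in\RR_{\geq 0}^V$ we write $|z|=\sum_vz_v$, and we compare vectors coordinatewise. If $a_1,\ldots,a_n$ lie in one simplex of $\Delta$, then
\begin{equation}
\label{sum}
\lambda(a_1)+\cdots+\lambda(a_n)=n\,\lambda\Big(\frac{a_1+\cdots+a_n}{n}\Big).
\end{equation}

Suppose that a positive integer $k_v$ is given for each $v\in V$. A {\em grid vector} is a vector $y\in\RR_{\geq0}^V$ such that $\supp y$ is a face, $|y|=1$, and $k_vy_v\in\ZZ$ for all $v$. We impose two conditions:
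\begin{enumerate}
\item[(G1)] Every grid vector equals $\lambda(a)$ for a lattice point $a$. We call these lattice points {\em grid points}.
\item[(G2)] If $z\in\RR_{\geq0}^V$ is supported on a face and $|z|=2$, then there is a grid vector $y\leq z$.
\end{enumerate}
Condition (G2) is modelled on the rounding argument which proves the normality of large dilations; see \cite{BGT}.

Let $\prec$ be a total order on $P\cap\ZZ^d$ in which the grid points come first. A pair $a\preceq b$ is called {\em reduced} if $a$ and $b$ lie in one simplex and $a$ is the first grid point among all grid points $a'$ with $\lambda(a')\leq\lambda(a)+\lambda(b)$. A sequence $a_1\preceq\cdots\preceq a_n$ is called reduced if all pairs $(a_i,a_j)$ with $i<j$ are reduced.

In a reduced sequence, all terms except possibly $a_n$ are grid points. Hence, with the notation $[z]_v=\lfloor k_vz_v\rfloor/k_v$, we have
\begin{equation}
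\label{floor}
[\lambda(a_1)+\cdots+\lambda(a_n)]=[\lambda(a_1)]+\cdots+[\lambda(a_n)] .
\end{equation}
Note also that a grid vector $y$ satisfies $y\leq z$ if and only if $y\leq[z]$. Our third condition is:
\begin{enumerate}
\item[(G3)] For every reduced sequence $a_1\preceq\cdots\preceq a_n$ with $n\geq3$, the vector $z=\sum_i\lambda(a_i)$ is supported on a face, and $a_1$ is the first grid point among all grid points $a'$ with $\lambda(a')\leq z$.
\end{enumerate}

\begin{Lemma}
\label{keylemma}
If {\em (G1), (G2)} and {\em (G3)} hold, then the nonzero binomials
$$
x_{a'}x_{b'}-x_ax_b,\qquad a'+b'=a+b,\quad(a,b)\mbox{ reduced},
$$
form a Gr\"obner basis of $I_P$ with initial monomials $x_{a'}x_{b'}$.
\end{Lemma}

\begin{proof}
Let $\psi$ be a convex function which induces $\Delta$. We compare monomials first by degree, then by the weights $\psi(a)$ of the variables, and finally by the reverse lexicographic order in which $x_a<x_b$ for $a\prec b$.

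Let $p\in2P\cap\ZZ^d$ and $z=2\lambda(p/2)$. By (G1) and (G2), there is a first grid point $a$ with $\lambda(a)\leq z$. The lattice point $b=p-a$ has the barycentric coordinates $z-\lambda(a)\geq0$. Hence $b\in P$, and $(a,b)$ is the unique reduced pair with sum $p$.

Let $\{a',b'\}$ be another pair with sum $p$. If $a'$ and $b'$ do not lie in one simplex, then
$$
\psi(a')+\psi(b')>2\psi(p/2)=\psi(a)+\psi(b).
$$
If they do, then the weights are equal and $\lambda(a'),\lambda(b')\leq z$, so $a\prec a'$ and $a\prec b'$. In both cases $x_{a'}x_{b'}>x_ax_b$.

Thus the monomials divisible by none of the indicated initial monomials are those of the reduced sequences. By (G3) and (\ref{sum}), the first term of a reduced sequence is determined by the length and the sum of the sequence. By induction, so is the whole sequence. Hence these monomials have distinct images under $\pi$, and they are linearly independent modulo $I_P$. The assertion follows.
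\end{proof}

\begin{Theorem}
\label{main1}
If every edge of a lattice $d$-polytope $P$ has length at least $\ell(d)=(2d)^{11d+8}$, then $I_P$ has a quadratic Gr\"obner basis.
\end{Theorem}

\begin{proof}
Take $\Delta$, the order on $V$ and the integers $k_v$ from Corollary \ref{flag}. We verify the conditions of Lemma \ref{keylemma}.

Let $y$ be a grid vector supported on a face $v_0<\cdots<v_r$. The point with barycentric coordinates $y$ is
$$
v_r+\sum_{i<r}(k_{v_i}y_{v_i})\,\frac{v_i-v_r}{k_{v_i}},
$$
which lies in $\ZZ^d$ by (\ref{chain}). Thus (G1) holds.

Let $z\geq0$ be supported on this face, with $|z|\geq2$. Since $r\leq d$ and $k_v\geq d+1$, we have $|[z]|>|z|-1\geq1$. Let $j$ be the first index with $\sum_{i\leq j}[z]_{v_i}\geq1$. Define the {\em initial part} $y$ of $[z]$ by
$$
y_{v_i}=[z]_{v_i}\quad(i<j),\qquad y_{v_j}=1-\sum_{i<j}[z]_{v_i},
$$
with all other coordinates zero. Since $k_{v_i}\mid k_{v_j}$ for $i<j$, this is a grid vector, and $y\leq z$. Thus (G2) holds. Moreover, $y$ is the lexicographically largest grid vector below $z$.

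List the grid points in decreasing lexicographic order of their coordinate vectors, and put the other lattice points after them in any order. Let $a_1\preceq\cdots\preceq a_n$ be reduced and $z=\sum_i\lambda(a_i)$. Any two vertices in $\supp z$ are adjacent, so $\supp z$ is a face because $\Delta$ is flag.

Let $w$ be the last vertex in $\supp\lambda(a_1)$. For each $i\geq2$, the vector $\lambda(a_1)$ is the initial part of $\lambda(a_1)+[\lambda(a_i)]$. Hence $[\lambda(a_i)]_v=0$ for all $v<w$. By (\ref{floor}), we obtain $[z]_v=\lambda_v(a_1)$ for all $v<w$, and $[z]_w\geq\lambda_w(a_1)$. Therefore $\lambda(a_1)$ is the initial part of $[z]$. This proves (G3).
\end{proof}

For a dilation we can do without a flag triangulation. We prefer instead the grid points whose coordinates are spread most evenly. A similar preference appears in Shibuta's treatment of Veronese subrings \cite{Shi}.

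\begin{Theorem}
\label{main2}
For every lattice $d$-polytope $P$ and every integer $c\geq d$, the ideal $I_{cP}$ has a quadratic Gr\"obner basis.
\end{Theorem}

\begin{proof}
We apply Lemma \ref{keylemma} to $cP$. Let $\Delta$ be a pulling triangulation on the vertices of $cP$. It is regular, and all its $d$-simplices contain the vertex pulled first \cite{DRS}. Label the vertices by $1,\ldots,N$ so that this vertex has the label $N$. Set $k_v=c$ for all $v$.

All vertices lie in $c\ZZ^d$, so (G1) holds. Let $z$ be as in (G2). The fractional parts of the numbers $cz_v$ add up to an integer smaller than $d+1$. Hence $\sum_v\lfloor cz_v\rfloor\geq2c-d\geq c$, which gives (G2).

For $\mu\in\ZZ_{\geq0}^N$, let
$$
T(\mu)=\{(j,v)\,|\,1\leq v\leq N,\ 1\leq j\leq\mu_v\}.
$$
Give $(j,v)$ the cost $jN+v$. These costs are distinct. Order the grid points $a$ by increasing total cost of $T(c\lambda(a))$, with ties broken arbitrarily, and put the other lattice points after them. If $z$ is supported on a face and $|[z]|\geq1$, then the first grid point below $z$ corresponds to the $c$ cheapest elements of $T(c[z])$.

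Let $a_1\preceq\cdots\preceq a_n$ be reduced. Set $z=\sum_i\lambda(a_i)$, $\mu=c\lambda(a_1)$ and $\sigma=\supp\mu$. Since each pair $(a_1,a_i)$ is reduced, we have:
\begin{enumerate}
\item[$(*)$] If $[\lambda(a_i)]_v>0$ for some $i\geq2$, then $(\mu_v+1,v)$ costs more than every element of $T(\mu)$.
\end{enumerate}
By $(*)$ and (\ref{floor}), the set $T(\mu)$ consists of the $c$ cheapest elements of $T(c[z])$. For (G3), it remains to show that $\supp z$ is a face.

If $\supp\lambda(a_i)\subset\sigma$ for all $i<n$, then $\supp z=\sigma\cup\supp\lambda(a_n)$. This is a face, since $(a_1,a_n)$ is reduced. Otherwise some grid point $a_i$ has a vertex $w\notin\sigma$ in its support. By $(*)$, all elements of $T(\mu)$ then have the form $(1,v)$ with $v<w$. Thus $\sigma$ has $c\geq d$ elements, and the face $\sigma\cup\{w\}$ must be a $d$-simplex. It contains the vertex $N$, and hence $w=N$. Consequently $\sigma\cup\{N\}$ is the only $d$-simplex containing $\sigma$. Each term of the sequence lies in a simplex together with $a_1$, so all terms lie in this simplex.
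\end{proof}

\begin{Example}
Let $P$ be the triangle with vertices $(0,0)$, $(2,1)$, $(1,2)$, labelled in this order. Then $I_P$ is generated by the cubic $x_{(0,0)}x_{(2,1)}x_{(1,2)}-x_{(1,1)}^3$. Thus Theorem \ref{main2} is sharp for $d=2$. Of the ten lattice points of $2P$, the six on the boundary are the grid points. For the sum $(4,4)$ we have $2[z]=(1,1,1)$, so the reduced pair is $((2,1),(2,3))$. Hence the Gr\"obner basis of $I_{2P}$ contains
$$
x_{(2,2)}^2-x_{(2,1)}x_{(2,3)},
$$
whose initial monomial is the square.
\end{Example}

\begin{Example}
\label{lower}
Let $P=\conv\{e_1,\ldots,e_d,-e_1-\cdots-e_d\}$. Coning its facets from the origin gives a unimodular triangulation, so $K[cP]$ is the $c$th Veronese subring of $K[P]$. The ring $K[P]$ is a hypersurface of degree $d+1$ in $d+2$ variables. If $2c\leq d$, the quadrics of $I_{cP}$ are therefore just those of the Veronese subring of the polynomial ring, and they do not generate $I_{cP}$. Hence neither threshold in Theorems \ref{main1} and \ref{main2} can be replaced by an integer smaller than $(d+1)/2$.
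\end{Example}

\section{Applications}

A lattice polytope $P$ corresponds to a normal projective toric variety $X$ with an ample line bundle $L$. The lengths of the edges of $P$ are the degrees of $L$ on the torus invariant curves. Thus Theorem \ref{main1} is a numerical criterion.

\begin{Corollary}
Let $L$ be a line bundle on a normal projective toric variety $X$ of dimension $d$, and suppose that $L\cdot C\geq\ell(d)$ for all torus invariant curves $C$. Then $\bigoplus_{n\geq0}H^0(X,L^n)$ is generated in degree one, and its ideal of relations has a Gr\"obner basis of quadratic binomials. If $X$ is Gorenstein and $A$ is an ample line bundle, this applies to $L=\omega_X\otimes A^m$ for all $m\geq\ell(d)+d+1$.
\end{Corollary}

\begin{proof}
The bundle $L$ is ample by the toric Kleiman criterion. Generation in degree one is the theorem of Gubeladze quoted in Section 1, and the Gr\"obner basis comes from Theorem \ref{main1}. In the Gorenstein case $\omega_X\otimes A^{d+1}$ is nef \cite{Fuj}, so $\omega_X\otimes A^m$ has degree at least $m-d-1$ on every curve.
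\end{proof}

The main theorem of \cite{AHOT} states that the toric ideal of a nested configuration $A(B_1,\ldots,B_r)$ has a quadratic Gr\"obner basis if those of $A,B_1,\ldots,B_r$ do. By Theorems \ref{main1} and \ref{main2}, each of these ingredients may be the set of lattice points of an arbitrary polytope with long edges, or of an arbitrary lattice polytope dilated by at least its dimension.

Theorem \ref{subdivision} also transfers results on unimodular simplices from dilations to polytopes with long edges. A lattice $d$-simplex is {\em unimodular} if its volume is $1/d!$, and {\em empty} if its vertices are its only lattice points. See \cite{HPPS} for a survey. The {\em standard} triangulation of a dilated unimodular triangle is the unimodular triangulation whose edges are parallel to its sides. We use two known results.

\begin{Theorem}[\cite{BG,SZ}]
\label{known}
{\em (a)} For each $d$ there is a number $\gamma_d$ such that $cQ$ is a union of unimodular simplices for every lattice $d$-polytope $Q$ and every integer $c\geq\gamma_d$.

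{\em (b)} If $S$ is an empty tetrahedron and $k$ is a composite number, then $kS$ has a unimodular triangulation which is standard on each facet.
\end{Theorem}

\begin{Corollary}
{\em (a)} For each $d$ there is a number $\ell'(d)$ such that every lattice $d$-polytope with edges of length at least $\ell'(d)$ is a union of unimodular simplices.

{\em (b)} There is a number $\ell''$ such that every lattice $3$-polytope with edges of length at least $\ell''$ has a unimodular triangulation.
\end{Corollary}

\begin{proof}
(a) Apply Theorem \ref{subdivision} with distinct primes $M_i\geq\gamma_d$, and cover each cell by Theorem \ref{known}(a).

(b) Let $(k_0,k_1,k_2,k_3)=(4,9,25,49)$, and apply Theorem \ref{subdivision} with $M_i=k_i^2$. For each $3$-dimensional cell $C$, choose $k(C)\in\{k_0,\ldots,k_3\}$ such that $C$ is $k(C)^2$-divisible. Let $\Lambda_C$ be the translate of $k(C)\ZZ^3$ containing the vertices of $C$. For a $2$-dimensional face $\tau$, let $n(\tau)$ be the least common multiple of the numbers $k(C)$ with $C\supset\tau$. Then $\tau$ is $n(\tau)$-divisible. Since lattice polygons have unimodular triangulations, we can fix a triangulation $T_\tau$ of $\tau$ into $n(\tau)$-fold dilations of unimodular triangles.

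Fix a cell $C$. On each facet $\tau$ of $C$, subdivide the triangles of $T_\tau$ in the standard way with respect to $\Lambda_C$. This gives a triangulation of the boundary of $C$ which uses all its points in $\Lambda_C$. Since $C$ is $k(C)^2$-divisible and $k(C)\geq4$, the interior of $C$ contains a point of $\Lambda_C$. Cone from this point, and then subdivide stellarly at the remaining interior points of $\Lambda_C$. Each resulting tetrahedron is a translate of $k(C)S$ with $S$ empty. Triangulate it by Theorem \ref{known}(b).

These triangulations agree within $C$. On each facet $\tau$ they induce the standard unimodular refinement of $T_\tau$, which does not depend on $C$. Hence they form a unimodular triangulation of the whole polytope.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHOT}
S. Aoki, T. Hibi, H. Ohsugi and A. Takemura,
Gr\"obner bases of nested configurations,
{\it J. Algebra} {\bf 320} (2008), 2583--2593.

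\bibitem{BCLLM}
S. Backman, N. Cheung, M. Laso\'n, G. Liu and M. Micha{\l}ek,
The Gr\"obner version of White's conjecture is false,
arXiv:2606.13960.

\bibitem{BG}
W. Bruns and J. Gubeladze,
Unimodular covers of multiples of polytopes,
{\it Doc. Math.} {\bf 7} (2002), 463--480.

\bibitem{BGT}
W. Bruns, J. Gubeladze and N. V. Trung,
Normal polytopes, triangulations, and Koszul algebras,
{\it J. Reine Angew. Math.} {\bf 485} (1997), 123--160.

\bibitem{DFMR}
J. A. De Loera, L. Ferroni, S. Morales and J. Rambau,
There are matroid toric ideals without quadratic Gr\"obner bases,
arXiv:2606.11014.

\bibitem{DRS}
J. A. De Loera, J. Rambau and F. Santos,
``Triangulations: Structures for Algorithms and Applications,''
Springer, Berlin, 2010.

\bibitem{DS}
P. Diaconis and B. Sturmfels,
Algebraic algorithms for sampling from conditional distributions,
{\it Ann. Statist.} {\bf 26} (1998), 363--397.

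\bibitem{ERT}
D. Eisenbud, A. Reeves and B. Totaro,
Initial ideals, Veronese subrings, and rates of algebras,
{\it Adv. Math.} {\bf 109} (1994), 168--187.

\bibitem{Fuj}
O. Fujino,
Notes on toric varieties from Mori theoretic viewpoint,
{\it Tohoku Math. J.} {\bf 55} (2003), 551--564.

\bibitem{Gub}
J. Gubeladze,
Convex normality of rational polytopes with long edges,
{\it Adv. Math.} {\bf 230} (2012), 372--389.

\bibitem{HH}
C. Haase and J. Hofmann,
Convex-normal (pairs of) polytopes,
{\it Canad. Math. Bull.} {\bf 60} (2017), 510--521.

\bibitem{HPPS}
C. Haase, A. Paffenholz, L. C. Piechnik and F. Santos,
Existence of unimodular triangulations --- positive results,
{\it Mem. Amer. Math. Soc.} {\bf 270} (2021), no. 1321.

\bibitem{Liu}
G. Liu,
Unimodular triangulations of sufficiently large dilations,
arXiv:2112.04654.

\bibitem{SZ}
F. Santos and G. M. Ziegler,
Unimodular triangulations of dilated 3-polytopes,
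{\it Trans. Moscow Math. Soc.} {\bf 74} (2013), 293--311.

\bibitem{Shi}
T. Shibuta,
Toric ideals for high Veronese subrings of toric algebras,
preprint, 2010.

\bibitem{Stu}
B. Sturmfels,
``Gr\"obner Bases and Convex Polytopes,''
Amer. Math. Soc., Providence, RI, 1996.

\bibitem{Stu2}
B. Sturmfels,
Equations defining toric varieties,
in ``Algebraic Geometry --- Santa Cruz 1995,''
Proc. Sympos. Pure Math. {\bf 62}, Part 2, Amer. Math. Soc., 1997, 437--449.

\end{thebibliography}

\end{document}
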